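\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\wh}{\widehat}

\begin{document}
\title{Profinite rigidity and property $T$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct infinite groups with Kazhdan's property \emph{T} which are determined by their finite
quotients among all finitely generated residually finite groups. They are the groups $\EL_n(R)$,
$n\geq 5$, over certain $4$-generated local $\F_p$-algebras $R$. Every countable virtually
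residually-$p$ group, and in particular every finitely generated linear group, embeds in one of them.
The proof combines a deformation argument for elementary groups with the construction of a
finitely generated noncommutative ring with the Artin approximation property.
\end{abstract}

{
\renewcommand{\thetheorem}{\arabic{theorem}}
\section*{Introduction}

Few infinite groups are known to be determined by their finite quotients, and to the best of our
knowledge none of them has Kazhdan's property \emph{T}. The obvious candidates, the groups
$\SL_n(\Z)$ with $n\geq 3$, are the subject of a well known problem, see
\cite[Question 11.4]{Bridson} and \cite[Problem 2.9]{KK}.

Theorem~\ref{main} below settles the existence problem: there are infinite Kazhdan groups which
are determined by their finite quotients. Moreover such groups can be made to contain any
prescribed finitely generated linear group.

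\medskip

Let $\wh\Gamma$ denote the profinite completion of a group $\Gamma$. Two finitely generated groups
have the same finite quotients if and only if their completions are isomorphic as topological
groups, see \cite[\S3.2]{RZ}.

\begin{definition}
A finitely generated residually finite group $\Gamma$ is \emph{profinitely rigid} (in the absolute
sense) if every finitely generated residually finite group $\Delta$ with
$\wh\Delta\simeq\wh\Gamma$ is isomorphic to $\Gamma$.
\end{definition}

The first profinitely rigid groups with non-abelian free subgroups were certain Kleinian and
Fuchsian groups, found by Bridson, McReynolds, Reid and Spitler~\cite{BMRS1,BMRS2}. Proofs for free
groups and surface groups have been announced by Goel, see the introduction of~\cite{KV}. Soluble
examples include free metabelian groups~\cite{Wyk} and several families of lamplighter
groups~\cite{Blachar,NW}. None of these groups has property \emph{T}. Property \emph{T} itself
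is not determined by the finite quotients~\cite{Aka}.

The closest earlier result on Kazhdan groups is due to McReynolds and Spitler~\cite{MS}: for
$n\geq 3$, a finitely generated residually finite group with the same completion as $\SL_n(\Z)$
embeds in $\SL_n(\Z)$ as a profinitely dense subgroup, and the same holds for many other higher
rank lattices. What is missing is the surjectivity of this embedding, and these lattices have
plenty of proper dense subgroups. We get around this by replacing $\Z$ with a noncommutative ring
built for the purpose.

\medskip

For a ring $R$, let $\EL_n(R)$ be the subgroup of $\GL_n(R)$ generated by the elementary matrices.
Property \emph{T} will come from the following result.

\begin{theorem}[Ershov and Jaikin-Zapirain, \cite{EJ1}]
\label{EJ}
If $R$ is a finitely generated associative ring with $1$ and $n\geq 3$, then $\EL_n(R)$ has
property \emph{T}.
\end{theorem}

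Our main result is:

\begin{theorem}
\label{main}
For every prime $p$ there is an infinite $4$-generated local $\F_p$-algebra $R$ such that
$\EL_n(R)$ is profinitely rigid for all $n\geq 5$. In particular there exist infinite profinitely
rigid groups with property \emph{T}.
\end{theorem}

There is much freedom in the choice of $R$. Call a group \emph{residually-$p$} if it embeds in a
Cartesian product of finite $p$-groups.

\begin{theorem}
\label{embed}
Let $H$ be a countable group with a residually-$p$ subgroup of finite index $r$. The ring $R$ in
Theorem~\ref{main} can be chosen so that $H$ embeds in $\EL_n(R)$ for all $n\geq\max(5,r+2)$.
\end{theorem}

A finitely generated linear group over any field is virtually residually-$p$ for some $p$, see
\cite[Chapter 4]{Weh}. Also, there are continuum many isomorphism types of finitely generated
residually-$2$ groups~\cite{Grig}, while a countable group has only countably many finitely generated
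subgroups. Hence:

\begin{corollary}
Every finitely generated linear group embeds in a profinitely rigid group with property \emph{T}.
There are continuum many pairwise non-isomorphic profinitely rigid groups with property \emph{T}.
\end{corollary}

Both theorems rest on the following statement about rings.

\begin{theorem}
\label{ring}
Let $H$ be a countable residually-$p$ group and put $c=180$. The algebra
$\F_p\langle\langle a,b,s,t\rangle\rangle$ of noncommutative power series has an infinite quotient $A$
by a closed ideal with the properties below. Here $\m$ is the maximal ideal of $A$ and $R$ is the
dense subring generated by $a,b,s,t$.
\begin{itemize}
\item[(A)] For every finite system of noncommutative polynomial equations in $d$ unknowns with
coefficients in $R$, the solutions in $R^d$ are dense among the solutions in $A^d$.
\item[(B)] Let $n\geq 5$ and let $\Lambda\leq \GL_n(R)$ be finitely generated. If the closure of
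$\Lambda$ in $\GL_n(A)$ contains $\EL_n(R)$, then so does $\Lambda$.
\item[(C)] For every $N\geq 2$ and every derivation $D:R\to\m^N/\m^{N+c}$ there is
$\gamma\in\m^{N-1}$ such that $D(r)\equiv\gamma r-r\gamma \bmod \m^{N+1}$ for all $r\in R$.
\item[(D)] $H$ embeds in the group of units $R^*$.
\end{itemize}
\end{theorem}

A priori there are uncountably many groups $\Delta$ to be compared with $\EL_n(R)$. However (C)
implies that the natural representation of any such $\Delta$ in $\GL_n(A)$ is determined, up to
conjugacy, by finitely many equations and congruences. Then (A) moves this representation into
$\GL_n(R)$, and (B) shows that its image is large enough. Conditions (A) and (B) amount to countably
many requirements, which can be met one at a time.

Condition (A) is a noncommutative form of Artin's approximation property~\cite{Artin}. Meeting
countably many requirements by relations of increasing degree is an idea of Golod~\cite{Golod}.
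Ershov and Jaikin-Zapirain~\cite{EJ2} used it to control all finitely generated subgroups of a
residually finite Kazhdan group, and our treatment of (B) is in the same spirit. Unlike these authors
we need to know the associated graded algebra exactly, in order to keep (C). We therefore use only
relations whose leading terms are taken from a list of monomials fixed in advance.

\medskip

We can also identify the completions of our groups.

\begin{theorem}
\label{completion}
Let $R$ and $A$ be as in Theorem~\ref{ring} and let $\Gamma=\EL_n(R)$ with $n\geq 5$. Then
$\wh\Gamma=\EL_n(A)$, and every element of $\Gamma$ is a product of a bounded number of elementary
matrices. A finite system of equations with coefficients in $\Gamma$ which can be solved in every
finite quotient of $\Gamma$ can be solved in $\Gamma$.
\end{theorem}

Our rings are given by infinitely many relations. We do not obtain a finitely presented example,
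and the method says nothing about $\SL_n(\Z)$.

\bigskip

The paper is arranged as follows. In Section~\ref{outline} we deduce Theorems~\ref{main}
and~\ref{embed} from Theorem~\ref{ring} and Lemma~\ref{local}. That lemma is proved in
Section~\ref{deform}. Section~\ref{words} introduces a family of algebras which satisfy (C), and in
Section~\ref{construction} we find the ring of Theorem~\ref{ring} in this family.
Theorem~\ref{completion}, which is not needed for the other results, is proved in Section~\ref{CSP}.

\bigskip

\textbf{Notation:} Rings are associative and, unless stated otherwise, have $1$. We write $E_{ij}$
for the matrix units, $e_{ij}(r)=1+rE_{ij}$ for $i\neq j$, and $\delta_l(u)$ for the diagonal matrix with
$u$ in place $l$ and $1$ elsewhere. With $[g,h]=ghg^{-1}h^{-1}$ we have
\begin{equation}
\label{comm}
[e_{ik}(r),e_{kj}(r')]=e_{ij}(rr')\qquad (i,j,k \mbox{ distinct}).
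\end{equation}
We put $X=\{a,b,s,t\}$, $P=\F_p\langle X\rangle$ and $\wh P=\F_p\langle\langle X\rangle\rangle$, and let
$\n$ be the maximal ideal of $\wh P$. A \emph{word} is a monomial in $X$, and $|w|$ is its length.
If $A\neq 0$ is a quotient of $\wh P$ by a closed ideal, then $\m^N=\sum_{|w|=N}wA$, and $A$ is the
inverse limit of the finite local rings $A/\m^N$.
}

\section{Proof of Theorems~\ref{main} and~\ref{embed}}
\label{outline}

We begin with some standard facts.

\begin{lemma}
\label{standard}
Let $S$ be a ring and $n\geq 3$.

(i) $\EL_n(S)$ is perfect. If $Y$ generates the ring $S$, then $\EL_n(S)$ is generated by the matrices
$e_{ij}(y)$ with $y\in Y\cup\{1\}$.

(ii) If $S$ is local, then every element of $\GL_n(S)$ has the form $e\,\delta_n(u)$, where $u\in S^*$
and $e$ is a product of elementary matrices whose number is bounded in terms of $n$. The subgroup
$\EL_n(S)$ is normal in $\GL_n(S)$ with abelian quotient.
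\end{lemma}
\textbf{Proof:}
Part (i) follows from (\ref{comm}). Over a local ring each column of an invertible matrix contains a
unit, so Gaussian elimination gives the decomposition in (ii). Diagonal matrices normalize each
subgroup $e_{ij}(S)$, so $\EL_n(S)$ is normal. By Whitehead's identity
$\delta_1(u)\delta_n(u)^{-1}\in\EL_n(S)$. Since $\delta_1(u)$ commutes with $\delta_n(u')$, the quotient is
abelian.
$\square$

\medskip

Let $R\subseteq A$ be as in Theorem~\ref{ring}, let $n\geq 5$ and put $\Gamma=\EL_n(R)$. An element of
$R\setminus\m$ has an inverse in $A$, and hence in $R$ by (A). So $R$ is local. The group $\Gamma$ is
infinite, finitely generated and perfect, and it has property \emph{T} by Theorem~\ref{EJ}. It is residually
finite because it lies in the profinite group $\GL_n(A)$. The inclusion extends to a continuous
homomorphism
$$
\pi:\wh\Gamma\to\GL_n(A).
$$
The image of $\pi$ is the closure of $\Gamma$. This is also the closure of $\EL_n(A)$, so it is normal
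in $\GL_n(A)$.

Now let $\Delta$ be a finitely generated residually finite group with $\wh\Delta\simeq\wh\Gamma$. We fix
such an isomorphism and view $\Delta$ as a dense subgroup of $\wh\Gamma$. Write $\Delta=F/K$ with $F$ free
of finite rank, and let $\rho$ be the composite
$$
F\to\Delta\to\wh\Gamma\stackrel{\pi}{\to}\GL_n(A).
$$
Although $\Delta$ need not be finitely presented, finitely many of its relations are enough to
recognize $\rho$:

\begin{lemma}
\label{local}
There is a finite set $W\subseteq K$ such that every homomorphism $\rho':F\to\GL_n(A)$ with
$\rho'(W)=\{1\}$ and $\rho'\equiv\rho \bmod\m^c$ is conjugate to $\rho$ by an element of $\GL_n(A)$.
\end{lemma}

A homomorphism from $F$ to $\GL_n$ which kills $W$ is given by the entries of the images of the
generators and of their inverses, subject to finitely many polynomial equations. The homomorphism $\rho$ is a
solution over $A$. By (A) there is a solution
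$$
\rho':F\to\GL_n(R)
$$
with $\rho'\equiv\rho\bmod\m^c$. By Lemma~\ref{local} it is conjugate to $\rho$, and in particular it
factors through $\Delta$.

The closure of $\rho(F)$ is the normal subgroup $\pi(\wh\Gamma)$. Therefore $\rho'(F)$ has the same
closure, and (B) gives $\rho'(F)\geq\Gamma$. On the other hand $\Delta$ is perfect, because it is finitely
generated and has no nontrivial finite abelian quotient. As $\GL_n(R)/\Gamma$ is abelian, we get
$\rho'(F)=\Gamma$.

We have found a surjection $\Delta\to\Gamma$. It induces a surjection $\wh\Delta\to\wh\Gamma$ between
isomorphic finitely generated profinite groups. Such a map is injective
\cite[Proposition 2.5.2]{RZ}. Since $\Delta$ embeds in $\wh\Delta$, the map $\Delta\to\Gamma$ is an
isomorphism. This proves Theorem~\ref{main}, for every ring $R$ provided by Theorem~\ref{ring}.

\bigskip

We turn to Theorem~\ref{embed}. Let $H_0\leq H$ have index $r$, with $H_0\leq\prod_m Q_m$ for some
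finite $p$-groups $Q_m$. Embed $Q_m$ in the $p$-group $Q_m\wr(\Z/|Q_m|\Z)$ as the constant functions.
The constant function $q$ is the commutator of the function $j\mapsto q^j$ with a shift. So each element
of $H_0$ is a commutator in the product of these wreath products. Hence $H_0\leq[H_1,H_1]$ for a
countable residually-$p$ group $H_1$. Apply Theorem~\ref{ring} to $H_1$. By Lemma~\ref{standard}(ii),
all diagonal matrices with entries in $H_0$ lie in $\EL_n(R)$.

The action on the cosets of $H_0$ embeds $H$ in $H_0\wr\mathrm{Sym}(r)$. We represent this wreath product
by monomial $n\times n$ matrices, letting each odd permutation also interchange the coordinates $r+1$ and
$r+2$. The permutation matrices which occur lie in $\SL_n(\F_p)=\EL_n(\F_p)$. Thus $H$ embeds in $\EL_n(R)$.

It remains to prove Lemma~\ref{local} and Theorem~\ref{ring}.

\section{Deformations of $\EL_n(R)$: Lemma~\ref{local}}
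\label{deform}

The argument follows Weil's principle that vanishing of first cohomology gives local
rigidity~\cite{Weil}. We first show that first order deformations of an elementary group come from
derivations of the ring. For commutative rings, compare~\cite{Rap}.

If $V$ is a bimodule over a ring $S$, we regard $S\oplus V$ as a ring with $V^2=0$.

\begin{lemma}
\label{cocycle}
Let $n\geq 5$, and suppose that $\eta:\EL_n(S)\to\Mat_n(V)$ satisfies
$\eta(gh)=\eta(g)h+g\eta(h)$. Then there are $C\in\Mat_n(V)$ and a derivation $D:S\to V$ such that
$$
\eta(g)=Cg-gC+D(g),
$$
where $D$ is applied to each entry of $g$.
\end{lemma}
\textbf{Proof:}
The maps $g\mapsto Cg-gC$ satisfy the same rule as $\eta$, so we may subtract them from $\eta$. Write
$\eta^{ij}(r)=\eta(e_{ij}(r))$. If $k\neq j$ and $l\neq i$, then $e_{ij}(r)$ commutes with $e_{kl}(1)$, and so
\begin{equation}
\label{star}
\eta^{ij}(r)E_{kl}-E_{kl}\,\eta^{ij}(r)=\eta^{kl}(1)\,rE_{ij}-rE_{ij}\,\eta^{kl}(1).
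\end{equation}
Let $m\neq i$, $k\neq j$ and $m\neq k$. Choose $l\notin\{i,j,k\}$. The $(m,l)$ entry of (\ref{star}) gives
$\eta^{ij}(r)_{mk}=0$. Thus all nonzero off-diagonal entries of $\eta^{ij}(r)$ lie in row $i$ or in
column $j$.

For distinct $i,j,k,l$, the $(k,j)$ and $(i,l)$ entries of (\ref{star}) give
\begin{equation}
\label{entries}
\eta^{ij}(r)_{lj}=-\eta^{kl}(1)_{ki}\,r,\qquad \eta^{ij}(r)_{ik}=-r\,\eta^{kl}(1)_{jl}.
\end{equation}
The first equation shows that $C_{li}:=\eta^{ij}(1)_{lj}$ does not depend on $j\notin\{i,l\}$: as $n\geq 5$,
the same $k$ can be used for any two values of $j$. Put $C_{ii}=0$. Now (\ref{entries}) reads
$$
\eta^{ij}(r)_{lj}=C_{li}\,r,\qquad \eta^{ij}(r)_{ik}=-r\,C_{jk}\qquad (k,l\notin\{i,j\}).
$$
These are the corresponding entries of $Ce_{ij}(r)-e_{ij}(r)C$, a matrix which vanishes outside row $i$ and
column $j$. After subtracting $Cg-gC$ we may assume that the only off-diagonal entry of $\eta^{ij}(r)$
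which can be nonzero is the $(i,j)$ entry.

The map $\varphi(g)=g+\eta(g)$ is a homomorphism to $\GL_n(S\oplus V)$. Take distinct $i,k,j$ and order the
indices so that these three come in this order. Then $\varphi(e_{ik}(r))$ and $\varphi(e_{kj}(1))$ are upper
triangular, with diagonal entries in the abelian group $1+V$. So their commutator $\varphi(e_{ij}(r))$ has
all diagonal entries equal to $1$. Hence
$$
\varphi(e_{ij}(r))=e_{ij}(r+D_{ij}(r))
$$
for some additive maps $D_{ij}:S\to V$, and (\ref{comm}) gives
\begin{equation}
\label{leib}
D_{ij}(rr')=D_{ik}(r)r'+rD_{kj}(r').
\end{equation}
The elements $\epsilon_{ij}=D_{ij}(1)$ satisfy $\epsilon_{ij}=\epsilon_{ik}+\epsilon_{kj}$ for distinct $i,j,k$.
It follows that $\epsilon_{ij}=-\epsilon_{ji}$, and then that $\epsilon_{ij}=\mu_i-\mu_j$, where $\mu_1=0$ and
$\mu_i=\epsilon_{i1}$ for $i>1$. Subtracting $Cg-gC$ for $C=\mathrm{diag}(\mu_1,\dots,\mu_n)$, we may assume that
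all $\epsilon_{ij}$ are zero. Putting $r'=1$ or $r=1$ in (\ref{leib}) now gives $D_{ij}=D_{ik}$ and
$D_{ij}=D_{kj}$. So all the $D_{ij}$ are equal to one map $D$, which is a derivation by (\ref{leib}). The
equality $\eta(g)=D(g)$ holds for elementary matrices, and therefore for all $g$.
$\square$

\bigskip

\noindent\textbf{Proof of Lemma~\ref{local}:}
Let $U$ be the kernel of the reduction of $\rho$ modulo $\m^c$ and put $U'=[U,U]U^p$. This is a normal
subgroup of finite index in $F$. Choose a finite set $W\subseteq K$ which maps onto $KU'/U'$.

Suppose that $\rho'$ kills $W$ and that $\rho'\equiv\rho\bmod\m^N$ for some $N\geq c$. We claim that
\begin{equation}
\label{step}
h_N^{-1}\rho' h_N\equiv\rho \bmod \m^{N+1}\quad\mbox{for some } h_N\in 1+\Mat_n(\m^{N-1}).
\end{equation}
The homomorphism $h_N^{-1}\rho'h_N$ again kills $W$, so the claim can be applied repeatedly, starting with $N=c$. The
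product $h_ch_{c+1}\cdots$ then converges to an element which conjugates $\rho'$ to $\rho$.

Let $V=\m^N/\m^{N+c}$, a finite bimodule over $A/\m^c$. For $f\in F$, let $\theta(f)\in\Mat_n(V)$ be the class of
$\rho'(f)-\rho(f)$. As $2N\geq N+c$, we have $\theta(ff')=\theta(f)\rho(f')+\rho(f)\theta(f')$. In other words
$$
\psi:F\to\GL_n\big((A/\m^c)\oplus V\big),\qquad \psi(f)=(\rho(f)\bmod\m^c)+\theta(f)
$$
is a homomorphism. It maps $U$ into the elementary abelian $p$-group $1+\Mat_n(V)$, so it kills $U'$. It also
kills $W$, and hence $K$. Thus $\psi$ is a homomorphism from $\Delta$ to a finite group, and it extends
continuously to $\wh\Delta=\wh\Gamma$. By density the extension has the form
$$
\psi(g)=(\pi(g)\bmod\m^c)+\eta(g),
$$
where $\eta:\wh\Gamma\to\Mat_n(V)$ is continuous.

Apply Lemma~\ref{cocycle} to the restriction of $\eta$ to $\Gamma$. We get a matrix $C$, which we lift to
$\Mat_n(\m^N)$, and a derivation $D:R\to V$. Let $\gamma$ be given by (C) and put
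$C'=C+\gamma\cdot 1\in\Mat_n(\m^{N-1})$. Then
$$
\eta(g)\equiv C'\pi(g)-\pi(g)C' \bmod\m^{N+1}
$$
for all $g\in\Gamma$, and by continuity for all $g\in\wh\Gamma$. In particular, for $f\in F$ the matrix
$C'\rho(f)-\rho(f)C'$ has entries in $\m^N$ and is congruent to $\rho'(f)-\rho(f)$ modulo $\m^{N+1}$.
For $h_N=1+C'$ we obtain
$$
h_N\rho(f)h_N^{-1}=\rho(f)+\big(C'\rho(f)-\rho(f)C'\big)h_N^{-1}\equiv\rho'(f)\bmod\m^{N+1},
$$
which is (\ref{step}).
$\square$

\section{Algebras with few derivations}
\label{words}

There are $84$ words of length $1$, $2$ or $3$. List them as $v_3,\dots,v_{86}$, and let $v_i$ be the
empty word for $i>86$. Define
$$
z_i=a\,s^i\,t\;v_i\;t\,s^i\,b\quad(i\geq 3),\qquad\qquad w_j=z_{100^j}\quad (j\geq 1).
$$
Note that $|z_i|<c$ for $i\leq 86$, and that $|w_l|>|w_i|+|w_j|$ whenever $l>\max(i,j)$. The words
$z_3,\dots,z_{86}$ will be responsible for (C) and the words $w_j$ for (D). The remaining $z_i$ are kept for
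use in Section~\ref{construction}.

\begin{lemma}
\label{overlap}
If occurrences of $z_i$ and $z_j$ in some word have a position in common, then $i=j$ and the
occurrences coincide.
\end{lemma}
\textbf{Proof:}
We may assume that the first letter of $z_j$ lies in $z_i$. The prefix $as^jt$ of $z_j$ contains no $b$, while
$z_i$ ends with $b$, so this whole prefix lies in $z_i$. But $as^3$ occurs in $z_i$ only at the beginning,
because $|v_i|\leq 3$ and $v_i$ is followed by $t$. So both occurrences start at the same place, and then $i=j$.
$\square$

\medskip

Fix an $\F_p$-algebra $B$ without $1$, with a basis $\beta_1,\beta_2,\dots$ such that
\begin{equation}
\label{B}
\beta_i\beta_j=\sum_{l>\max(i,j)}\lambda_{ij}^l\beta_l\qquad\mbox{(finite sums)}.
\end{equation}

\begin{definition}
Let $J$ be a set of integers $\geq 3$ which contains $3,\dots,86$ and no power of $100$. For $i\in J$ let
$f_i\in\n^{|z_i|+1}$, with $f_i=0$ for $i\leq 86$. The quotient $A$ of $\wh P$ by the closed ideal
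corresponding to the relations
\begin{equation}
\label{relations}
z_i=f_i\quad(i\in J),\qquad\qquad w_iw_j=\sum_l\lambda_{ij}^l w_l\quad (i,j\geq 1)
\end{equation}
is called an \emph{admissible algebra}.
\end{definition}

The left hand sides in (\ref{relations}) are the \emph{forbidden} words. For a forbidden word $y$ we denote
the corresponding right hand side by $f(y)$; it always lies in $\n^{|y|+1}$. A word is \emph{reduced} if it
has no forbidden subword.

\begin{lemma}
\label{basis}
If $A$ is admissible, then the reduced words of length $N$ form a basis of $\m^N/\m^{N+1}$. Hence the graded algebra
$\bar A=\bigoplus_N\m^N/\m^{N+1}$ is the quotient of $P$ by the forbidden words.
\end{lemma}
\textbf{Proof:}
This is the argument of Bergman's diamond lemma~\cite{Berg}. We define a linear map $\nu$ from
$\wh P/\n^{N+1}$ to the span of the reduced words of length at most $N$, such that $\nu$ fixes these words and
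\begin{equation}
\label{nu}
\nu(gyh)=\nu(gf(y)h)
\end{equation}
for all words $g,h$ and all forbidden $y$. We use downward induction on length. If $|gyh|>N$, both sides of
(\ref{nu}) are zero.

Suppose that $u$ is not reduced, and that $\nu$ is defined and satisfies (\ref{nu}) on all longer words. We define
$\nu(u)$ by (\ref{nu}), and must check that two different occurrences of forbidden words in $u$ give the same
value. If they are disjoint, say $u=gyhy'g'$, then by induction both values are equal to
$\nu(gf(y)hf(y')g')$. Otherwise Lemma~\ref{overlap} shows that they are the subwords $w_iw_j$ and $w_jw_k$ in
$u=gw_iw_jw_kh$. By induction the two values are then
$$
\sum_{l,m}\lambda_{ij}^l\lambda_{lk}^m\,\nu(gw_mh)\quad\mbox{and}\quad
\sum_{l,m}\lambda_{jk}^l\lambda_{il}^m\,\nu(gw_mh),
$$
and these agree because $B$ is associative.

By (\ref{nu}), $\nu$ vanishes on the kernel of $\wh P/\n^{N+1}\to A/\m^{N+1}$. By the same induction, $u-\nu(u)$
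lies in this kernel for each word $u$. So the reduced words of length at most $N$ form a basis of $A/\m^{N+1}$.
As the non-reduced words of length $N$ lie in $\m^{N+1}$, the lemma follows.
$\square$

\medskip

In particular an admissible algebra is infinite, since all powers of $t$ are reduced.

\begin{lemma}
\label{derivation}
Every admissible algebra satisfies condition (C) of Theorem~\ref{ring}.
\end{lemma}
\textbf{Proof:}
Let $N\geq 2$ and let $D:R\to\m^N/\m^{N+c}$ be a derivation. Define a derivation $\partial:P\to\bar A$ by
sending each letter $x$ to the class of $D(x)$ in $\bar A_N=\m^N/\m^{N+1}$. For $i\leq 86$ we have $z_i=0$ in $R$. Expanding
$D(z_i)=0$ by the Leibniz rule and using $|z_i|<c$, we get
\begin{equation}
\label{kills}
\partial(z_i)=0\qquad(3\leq i\leq 86).
\end{equation}
We shall find $\gamma\in\bar A_{N-1}$ with $\partial(x)=\gamma x-x\gamma$ for all $x\in X$. Any lift of $\gamma$ to $\m^{N-1}$
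will then satisfy (C), since two derivations $R\to\m^N/\m^{N+1}$ which agree on $X$ are equal.

Say that a reduced word \emph{appears} in an element of $\bar A$ if its coefficient there is nonzero. We shall use repeatedly
that every forbidden word begins with $a$ and ends with $b$.

\medskip

\emph{Step 1. If $1\leq|v|\leq 3$, then every word which appears in $\partial(v)$ begins or ends with $v$.}

Let $v=v_i$ and write $z_i=gvh$ with $g=as^it$ and $h=ts^ib$. Let $u$ be a reduced word of length
$N+|v|-1$ which neither begins nor ends with $v$.

We check that $guh$ is reduced. A forbidden subword cannot lie inside $u$, so it must begin at the first
letter of $g$ or end at the last letter of $h$. In the first case $guh$ begins with some $z_j$. Comparing the
initial powers of $s$ gives $j=i$, and so $u$ begins with $v$. In the second case $u$ ends with $v$ for the same reason. Both are
excluded.

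By (\ref{kills}) we have
$$
\partial(g)\,vh+g\,\partial(v)\,h+gv\,\partial(h)=0 .
$$
The word $guh$ does not end with $vh$ or begin with $gv$, so it appears in neither the first nor the third
summand. Hence it does not appear in the second, which means that $u$ does not appear in $\partial(v)$.

\medskip

\emph{Step 2. After subtracting an inner derivation we may assume that, for $x\in\{s,t\}$, every word which
appears in $\partial(x)$ both begins and ends with $x$.}

Let $u$ be a reduced word of length $N-1$ and let $x,y\in\{s,t\}$. Then $xuy$ is reduced. Let $\ell_x(u)$ be the
coefficient of $xu$ in $\partial(x)$, and $r_y(u)$ the coefficient of $uy$ in $\partial(y)$. The coefficient
of $xuy$ in $\partial(xy)$ is $\ell_x(u)+r_y(u)$. By Step 1 this is zero if $u$ does not end with $x$ and does not
begin with $y$. There is at least one such $x$ and at least one such $y$. So there is $\gamma_u\in\F_p$ with
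$$
\begin{array}{ll}
r_y(u)=\gamma_u & \mbox{whenever $u$ does not begin with $y$},\\
\ell_x(u)=-\gamma_u & \mbox{whenever $u$ does not end with $x$}.
\end{array}
$$
Put $\gamma=\sum_u\gamma_uu$. The inner derivation $q\mapsto\gamma q-q\gamma$ has the same coefficients in these
positions. It also satisfies (\ref{kills}), so Step 1 remains valid after we subtract it from $\partial$. Now a word
which appears in $\partial(x)$, for $x\in\{s,t\}$, begins with $x$ if and only if it ends with $x$. By Step 1 it does both.

\medskip

\emph{Step 3. Now $\partial=0$.}

Suppose that $u$ appears in $\partial(q)$ for some $q\in X$, so that $|u|=N\geq 2$. Choose $x\in\{s,t\}$ different from the
last but one letter of $u$, and $y\in\{s,t\}$ different from the second letter of $u$. Then the reduced word $xuy$
neither begins nor ends with $v=xqy$. We have
$$
\partial(v)=\partial(x)\,qy+x\,\partial(q)\,y+xq\,\partial(y).
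$$
By Step 2, all words which appear in the first summand end with $v$, and all those in the third begin with $v$. Since
$xuy$ appears in the second summand, it appears in $\partial(v)$. This contradicts Step 1.
$\square$

\section{Construction of the ring: Theorem~\ref{ring}}
\label{construction}

Embed $H$ in a product $\prod_{m\geq 1}Q_m$ of nontrivial finite $p$-groups. The augmentation ideal $I_m$ of
$\F_p[Q_m]$ is nilpotent. Choose a basis of $I_m$ adapted to the filtration by its powers, and order it by
increasing depth. Listing these bases one after another, we get a basis $\beta_1,\beta_2,\dots$ of
$B=\bigoplus_m I_m$ which satisfies (\ref{B}). We use this algebra $B$ from now on.

For any admissible $A$, the relations (\ref{relations}) show that the continuous linear map
$$
\iota:\prod_m I_m\to A,\qquad \sum_j\mu_j\beta_j\mapsto\sum_j\mu_jw_j
$$
is multiplicative. It is injective by Lemma~\ref{basis}, because the $w_j$ are reduced words of distinct lengths. So
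$$
h=(h_m)_m\mapsto 1+\iota\big((h_m-1)_m\big)
$$
embeds $H$ in $A^*$. The image of $h$ is represented by a series $\xi_h\in\wh P$ which does not depend on $A$.

\medskip

We build $A$ in stages. A \emph{stage} consists of an admissible algebra $A'$ with finite set $J$, together with an integer
$M$. We write $\m'$ for the maximal ideal of $A'$. Call $z_i$ \emph{fresh} if $i\notin J$, $i$ is not a power of $100$, and
$|z_i|\geq M$. There are always infinitely many fresh words. Starting from $J=\{3,\dots,86\}$ and $M=1$, we
allow two moves:
\begin{itemize}
\item add a relation $z=f$, where $z$ is fresh and $f\in\n^{|z|+1}$;
\item increase $M$.
\end{itemize}
The algebra $A$ defined by all the relations added during a sequence of moves is admissible. So it is infinite
and satisfies (C). For each stage $(A',M)$, the algebra $A$ is a quotient of $A'$, and
\begin{equation}
\label{frozen}
A/\m^M=A'/(\m')^M,
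\end{equation}
because all later relations lie in $\n^M$.

We describe three countable families of tasks. Each task can be carried out from any stage in finitely many moves.
We arrange all the tasks in one sequence and carry them out in turn.

\bigskip

\textbf{Tasks for (D).}
Any given series $\xi\in\wh P$ can be \emph{absorbed} into $R$ by one move. Take a fresh word $z$, write
$\xi=\xi_0+f$ with $\xi_0\in P$ and $f\in\n^{|z|+1}$, and add the relation $z=f$. From then on $\xi$ has the same
image as the polynomial $\xi_0+z$. For each $h\in H$ there is one task, which is to absorb $\xi_h$. This gives (D).

\bigskip

\textbf{Tasks for (A).}
There is one task for each $d$, each finite set $\Sigma\subset\F_p\langle X,Y_1,\dots,Y_d\rangle$, each $u\in P^d$ and each $N\geq 1$.
Let $(A',M)$ be the current stage.

If the system $\Sigma=0$ has a solution in $(A')^d$ congruent to $u$ modulo $(\m')^N$, we lift the coordinates of one such
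solution to $\wh P$ and absorb them. If not, then by compactness there is $M'\geq N$ such that there is no such
solution in $A'/(\m')^{M'}$, and we increase $M$ so that $M\geq M'$.

To verify (A), let $\xi\in A^d$ be a solution of $\Sigma=0$ and let $N\geq 1$. Choose $u\in P^d$ congruent to $\xi$ modulo $\m^N$.
By (\ref{frozen}), the second alternative cannot have occurred in the corresponding task. So there is a solution in $R^d$
congruent to $\xi$ modulo $\m^N$.

\bigskip

\textbf{Tasks for (B).}
There is one task for each $n\geq 5$ and each finite set $T\subset\Mat_n(P)\cap\GL_n(\wh P)$. Let $(A',M)$ be the current stage.

If for some $M'$ the image of $\langle T\rangle$ in $\GL_n(A'/(\m')^{M'})$ does not contain $\EL_n(A'/(\m')^{M'})$, we increase
$M$ so that $M\geq M'$ and do nothing else.

Suppose instead that the image contains $\EL_n(A'/(\m')^{M'})$ for every $M'$. This remains true when further relations are added.
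We claim that for any $e\in\EL_n(P)$ and any index $l$ we can arrange, in finitely many moves, that the image of
$\langle T\rangle$ contains $e\,\delta_l(u)$ for some unit $u$.

By symmetry we may take $l=n$. Choose distinct fresh words $\zeta_{ij}$, one for each position $(i,j)\neq(n,n)$. There is a
matrix $Z\in\EL_n(\wh P)$ such that $Z-1$ has the entry $\zeta_{ij}$ in each of these positions. Indeed, the prescribed entries
of $Z$ form a block $Y\in\GL_{n-1}(\wh P)$, a column $y$ and a row $y'$. By Lemma~\ref{standard}(ii) there is a unit
$\sigma$ with $\mathrm{diag}(Y,\sigma)\in\EL_n(\wh P)$, and we can take
$$
Z=\begin{pmatrix}1&0\\ y'Y^{-1}&1\end{pmatrix}
\begin{pmatrix}Y&0\\ 0&\sigma\end{pmatrix}
\begin{pmatrix}1&Y^{-1}y\\ 0&1\end{pmatrix}
=\begin{pmatrix}Y&y\\ y'&*\end{pmatrix}.
$$
Let $M'$ exceed the lengths of all the $\zeta_{ij}$. Choose $g\in\langle T\rangle$ with the same image as $eZ$ in
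$\GL_n(A'/(\m')^{M'})$. Then in $A'$ we have
$$
(e^{-1}g-1)_{ij}=\zeta_{ij}-f_{ij}\qquad\mbox{for } (i,j)\neq(n,n),
$$
with suitable $f_{ij}\in\n^{M'}$. Add the $n^2-1$ relations $\zeta_{ij}=f_{ij}$. In the new algebra $e^{-1}g=\delta_n(u)$, and $u$ is a
unit because this matrix is invertible. This proves the claim.

Apply the claim to every index $l$ and every $e=e_{ij}(x)$ with $x\in X\cup\{1\}$. If $i,j,k,l,l'$ are five distinct indices, then
$$
\big[\,e_{ik}(x)\,\delta_l(u),\ e_{kj}(1)\,\delta_{l'}(u')\,\big]=e_{ij}(x)
$$
for all units $u,u'$. So the image of $\langle T\rangle$ in $\GL_n(A)$ contains all these matrices $e_{ij}(x)$. By
Lemma~\ref{standard}(i) it contains $\EL_n(R)$.

To verify (B), let $\Lambda$ be as in that condition, and lift a finite generating set of $\Lambda$ to $T\subset\Mat_n(P)$. The matrices in
$T$ are invertible modulo $\n$, and hence over $\wh P$. The image of $\Lambda$ in $\GL_n(A/\m^{M'})$ contains
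$\EL_n(A/\m^{M'})$ for all $M'$. By (\ref{frozen}), the first alternative cannot have occurred in the task for $T$. Therefore
$\Lambda\geq\EL_n(R)$.

\medskip

All four conditions of Theorem~\ref{ring} have now been verified, so the proofs of Theorems~\ref{main} and~\ref{embed} are complete.
$\square$

\section{The profinite completion of $\Gamma$}
\label{CSP}

Here we prove Theorem~\ref{completion}. We first write $\wh\Gamma$ as a finite product of closures of elementary subgroups,
by the compactness argument which Kassabov and Nikolov~\cite{KN} used for $\SL_n(\Z[x_1,\dots,x_k])$. The uniform bound
for the finite quotients comes from the following special case of \cite[Theorem 1.2]{NS}.

\begin{theorem}[Nikolov and Segal]
\label{NS}
Let $Y$ be a symmetric generating set of a finite group $G$. Every element of $[G,G]$ is a product of commutators $[g,y]$,
with $g\in G$ and $y\in Y$, whose number is bounded in terms of $|Y|$.
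\end{theorem}

The group $\Gamma$ is perfect and is generated by finitely many elementary matrices. By Lemma~\ref{standard}(ii), a conjugate
of an elementary matrix is a product of a bounded number of elementary matrices. So Theorem~\ref{NS} gives a sequence of
positions $(i_1,j_1),\dots,(i_L,j_L)$ such that
$$
\Phi(r_1,\dots,r_L)=e_{i_1j_1}(r_1)\cdots e_{i_Lj_L}(r_L)
$$
maps $R^L$ onto every finite quotient of $\Gamma$. The same formula defines $\Phi$ on $A^L$.

Let $\Gamma_0$ be a normal subgroup of finite index in $\Gamma$. By (\ref{comm}), the set
$$
I=\{r\in R \mid e_{ij}(r)\in\Gamma_0\mbox{ for all } i\neq j\}
$$
is an ideal of finite index in $R$. As $R$ is local, $I$ contains $(R\cap\m)^N$ for some $N$. An element of $R\cap\m^N$ can be written as
$\sum_{|w|=N}w\xi_w$ with $\xi_w\in A$, and by (A) we can take $\xi_w\in R$. Thus $R\cap\m^N=(R\cap\m)^N\subseteq I$.

It follows that each homomorphism $e_{ij}:R\to\wh\Gamma$ extends continuously to $A$. We get a continuous map
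$$
\wh\Phi:A^L\to\wh\Gamma,\qquad \pi\circ\wh\Phi=\Phi,
$$
which agrees with $\Phi$ on $R^L$. Its image is compact and dense, so $\wh\Phi$ is surjective. The image of $\pi$ is therefore
$\Phi(A^L)\subseteq\EL_n(A)$. Since this image is also the closure of $\EL_n(A)$, it is equal to $\EL_n(A)$.

Suppose that $\wh\Phi(\xi)\in\ker\pi$. Then $\xi$ solves the polynomial system $\Phi(\xi)=1$. By (A) it is a limit of solutions in $R^L$.
The map $\wh\Phi$ takes the value $1$ on these, so $\wh\Phi(\xi)=1$. Hence $\pi$ is an isomorphism from $\wh\Gamma$ onto $\EL_n(A)$.

For $g\in\Gamma$ the system $\Phi(\xi)=g$ has a solution over $A$, and therefore over $R$. So $g$ is a product of $L$ elementary matrices.

Finally, consider a finite system of group equations with coefficients in $\Gamma$ which can be solved in every finite quotient. By
compactness it has a solution in $\wh\Gamma=\Phi(A^L)$. Replace each unknown by $\Phi$ of $L$ new unknowns. The entries of $\Phi$ and of its
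inverse matrix are polynomials, so we obtain a finite polynomial system with coefficients in $R$ which has a solution in $A$. By (A) it has a
solution in $R$, and this gives a solution of the original system in $\Gamma$.
$\square$

\end{document}
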